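# On restricted projections to planes in $\mathbb R^n$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Phi_\theta:\mathbb R^n\to\mathbb R^2$ be a smooth family of maps, not necessarily linear. Suppose that every vector in the kernel of $D\Phi_\theta$ leaves it to first order as $\theta$ varies, and that no plane is collapsed by $D\Phi_\theta$ to infinite order in $\theta$. We prove that $\dim\Phi_\theta(A)=\min\{2,\dim A\}$ for every Borel set $A$ and almost every $\theta$. If $\dim A>2$, we obtain positive area and the expected lower bound for fibres. As an application, under a finite-type curvature condition, a family of geodesics of dimension greater than $2$ in a Riemannian $3$-manifold covers positive volume.

## 1. Introduction

Let $U\subset\mathbb R^d$ and $\Omega\subset\mathbb R^n$ be open, and let $\Phi:U\times\Omega\to\mathbb R^2$ be smooth. Write $\Phi_\theta=\Phi(\theta,\cdot)$ and $L_{\theta,x}=D\Phi_\theta(x)$. We call $\Phi$ *non-degenerate* if the following hold at every $(\theta,x)$.

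- **(T)** No $v\ne0$ satisfies $L_{\theta,x}v=0$ and $\partial_{\theta_i}L_{\theta,x}v=0$ for all $i$.
- **(N)** For each $2$-plane $W\subset\mathbb R^n$, the function $\theta'\mapsto\det(L_{\theta',x}|_W)$ does not vanish to infinite order at $\theta$.

**Theorem 1.** *If $\Phi$ is non-degenerate and $A\subset\Omega$ is Borel, then $\dim\Phi_\theta(A)=\min\{2,\dim A\}$ for almost every $\theta$.*

**Theorem 2.** *Let $\Phi$ be non-degenerate, $s>2$, and let $m$ be compactly supported in $\Omega$ with $m(B(x,r))\le r^s$ for all $x,r$. For almost every $\theta$, the measure $\rho_\theta=\Phi_{\theta\#}m$ is absolutely continuous, and*
$$\dim\big(\operatorname{supp}m\cap\Phi_\theta^{-1}(w)\big)\ge s-2\quad\text{for $\rho_\theta$-almost every }w.$$
*In particular, if $\dim A>2$, then $\Phi_\theta(A)$ has positive area for almost every $\theta$.*

For an analytic family of linear maps with $U$ connected, (N) says that no plane is collapsed by every $\Phi_\theta$, which is plainly necessary. The theorems therefore characterize Marstrand's property among all such families satisfying (T).

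Condition (T) imposes $2d+2$ linear equations on $v$, so it is generic when $d\ge(n-2)/2$. We have not been able to remove it. Thus one-parameter families in $\mathbb R^n$ with $n\ge5$ are not covered, nor are targets of dimension three or more.

**Corollary 1.** *Let $M$ be a Riemannian $3$-manifold. Assume that along every geodesic $\sigma$, and for every parallel orthonormal normal frame $e_1,e_2$, the function $\langle R(e_1,\sigma')\sigma',e_2\rangle$ has no zero of infinite order.*

1. *The union of a Borel family of geodesics of dimension $s$ has dimension at least $1+\min\{2,s\}$, and has positive volume if $s>2$.*
2. *A finite flow-invariant measure on the unit tangent bundle, with lower local dimension greater than $3$ almost everywhere, projects to an absolutely continuous measure on $M$.*

*Proof.* Locally, write geodesics as graphs $t\mapsto(t,\Phi_t(x))$ with $x\in\mathbb R^4$. Then $L_{t,x}v$ represents a normal Jacobi field, and (T) is uniqueness for the Jacobi equation.

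If (N) fails, two independent Jacobi fields have formal Taylor series $f_1e$ and $f_2e$, with $|e|=1$. In a parallel frame,
$$2f_i'\langle e',e^\perp\rangle+f_i\langle e''+R(e,\sigma')\sigma',e^\perp\rangle=0,\qquad i=1,2.$$
The Wronskian of $f_1,f_2$ is nonzero. Hence $e$ is parallel and the curvature term vanishes to infinite order, contrary to hypothesis.

Now apply Theorems 1 and 2 on each slice $t=\text{const}$. In part 2 the measure is locally $m\times dt$, where $m$ is a countable sum of Frostman measures with exponents greater than $2$. ∎

### 1.1. Background of the problem

The transversality method of Peres and Schlag [15] gives Marstrand's theorem when $\partial_\theta(L_{\theta,x}v)$ is onto $\mathbb R^2$ for all nonzero kernel vectors $v$. This requires $d\ge n-1$.

The first case beyond transversality is a curve of orthogonal projections in $\mathbb R^3$. It was settled by Gan, Guo, Guth, Harris, Maldague and Wang [4], whose two conclusions, on dimension and on area, we generalize. Later work treats osculating spaces of curves [5, 8] and hyperplanes [11]. These arguments rely on special linear structure, and [11] describes the general problem in intermediate rank and corank as wide open. The papers [14, 3] study a different class, that of spread-out families.

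For nonlinear maps $\mathbb R^3\to\mathbb R^2$, Nadjimzadah [12] obtained dimension $1.697$ for images of two-dimensional sets under stable curvature hypotheses.

The hypothesis in Corollary 1 is in the spirit of Sogge's chaotic curvature [16]. Part 2 is a three-dimensional counterpart of the theorem of Ledrappier and Lindenstrauss for surfaces [10].

### 1.2. An overview of the method

As in [4], we estimate the high-frequency part of $\rho_\theta$. If it is large, the curves $t\mapsto(t,\Phi_{\theta(t)}(x))$ in $\mathbb R^3$ correlate with one bounded function of frequency $\delta^{-1}$. We show that many of them then lie within $\delta$ of a single polynomial surface. Condition (N) forbids this.

The surfaces start at length $\delta$ and are lengthened in small steps. A counting argument shows that, at almost every step, nearby surfaces are vertical translates of one another. Plancherel's theorem then gives a planar function that oscillates polynomially along many families of parallel lines. An inverse theorem identifies its phase as a polynomial, which is the correction needed to lengthen the surface.

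These surfaces are curved relatives of the planes and grains of Katz, Łaba and Tao [9] and of Wang and Zahl [18]. We use no Kakeya theorem. The two deep inputs are decoupling for the moment curve and Fourier decay for multiplicative convolutions. They are stated in the appendices.

**Notation.** We argue along sequences $\delta\to0$ and pass to subsequences freely. We write $a\lessapprox b$ for $a\le\delta^{-o(1)}b$, and $a\approx b$ when this holds both ways. A subset is *large* if its relative measure is $\gtrapprox1$. Scales are dyadic, and $e(x)=e^{2\pi ix}$.

## 2. Proof of Theorems 1 and 2

Both theorems are local, so we restrict $\theta$ and $x$ to small balls. Then (T) and (N) give, for some $j_0$,
$$|\Phi(\theta,x)-\Phi(\theta,x')|+|\partial_\theta\Phi(\theta,x)-\partial_\theta\Phi(\theta,x')|\gtrsim|x-x'|,\tag{2.1}$$
$$|\{\theta:|\det(L_{\theta,x}|_W)|\le\kappa\}|\lesssim\kappa^{1/j_0}.\tag{2.2}$$
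These bounds, and everything below, are uniform over the rescaled maps $r^{-1}(\Phi(\theta,x_0+rx)-\Phi(\theta,x_0))$.

### 2.1. A high-frequency estimate

Let $P_\delta$ be a Littlewood–Paley projection to frequencies $\sim\delta^{-1}$, and put $\omega_\delta=\delta^{-2}(1+|\cdot|/\delta)^{-3}$.

**Theorem 3.** *For $s>0$ and $0<c<1/10$ there is $c'>0$ such that, whenever $m(B(x,r))\le r^s$ for all $x,r$,*
$$\iint|P_\delta\rho_\theta|\,\mathbf 1\{\rho_\theta*\omega_\delta\ge\delta^{s-2-c}\}\,dw\,d\theta\lesssim\delta^{c'}\|m\|.$$

*Proof that Theorem 3 implies Theorems 1 and 2.* Let $b_\theta$ be the sum of the integrands over $\delta\le\delta_0$, so that $\iint b_\theta\lesssim\delta_0^{c'}\|m\|$. Since $|P_\delta\rho_\theta|\lesssim\rho_\theta*\omega_\delta$, the Littlewood–Paley partial sum of $\rho_\theta$ down to scale $\delta$ is at most a constant times
$$\delta_0^{-2}+\sum_{\delta\le\delta'\le\delta_0}(\delta')^{s-2-c}+b_\theta.$$

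For $s\le2$, take $\delta_0=\delta^{c/2}$. The total $\rho_\theta$-mass of the $\delta$-squares of mass at least $C\delta^{s-c}$ has $\theta$-integral $\lesssim\delta^{cc'/2}$. The Borel–Cantelli and Frostman lemmas give Theorem 1.

For $s>2$, take $c<s-2$. The partial sums have a locally integrable majorant, so $\rho_\theta$ is absolutely continuous. Taking $\delta_0\sim\lambda^{-1/2}$ gives
$$\iint_{\rho_\theta>\lambda}\rho_\theta\lesssim\lambda^{-c'/2}\|m\|.$$
Apply this, after rescaling, to $m|_Q$ for each dyadic $r$-cube $Q$, with $\lambda=r^{-\epsilon}$. Sum over $Q$ and use Borel–Cantelli. For almost every $(\theta,x)$ and all small cubes $Q\ni x$, the density of $\Phi_{\theta\#}(m|_Q)$ at $\Phi_\theta(x)$ is at most $r^{s-2-\epsilon}$. Dividing by $\rho_\theta(\Phi_\theta(x))>0$ gives the mass of $Q$ under the fibre measure. The mass distribution principle finishes the proof. ∎

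### 2.2. Reduction to curves in $\mathbb R^3$

Fix $\gamma,\beta_0\in(0,1/10)$ and an integer $n_0$. Let $J_0\subset[0,1]$ be a dyadic interval with $|J_0|\approx\delta^\gamma$. Let $(\mathcal X,m)$ be a probability space of curves $X=(y_X,z_X)$, given by polynomials of degree at most $n_0$ with bounded coefficients. Put $\mathbf P=m\times dt$ and
$$A_Ih(X)=\frac1{|I|}\int_Ih(t,y_X(t),z_X(t))\,dt.$$
A *voxel* is a cell of the $\delta^4\times\delta^4\times\delta$ grid. A pair $(X,t)$ lies in the voxel containing $(t,y_X(t),z_X(t))$.

**Theorem 4.** *Let $|f|\le1$ have Fourier support, in $(y,z)$, in $\{|\xi|\lesssim\delta^{-1},\ |\xi_z|\gtrsim\delta^{-1}\}$. Suppose that $G_0\subset\mathcal X\times J_0$ is large, and that:*

- *(a) $|A_If(X)|\gtrapprox1$ whenever $(X,t)\in G_0$ and $I\subset J_0$ is a dyadic interval containing $t$;*
- *(b) each voxel $V$ meeting $G_0$ has $\mathbf P(G_0\cap V)\approx d_0|V|$, and the proportion of $G_0\cap V$ on which $y_X'(t)$ lies in a given interval of length $r\ge\delta$ is $\lessapprox r^{\beta_0}$.*

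*Then there are an interval $I$ with $|I|\ge\delta^{3\gamma}$, a set $\mathcal C$ with $m(\mathcal C)\ge\delta^{1+4\gamma}d_0$, and a polynomial $\varphi(t,y)$, such that*
$$|z_X(t)-\varphi(t,y_X(t))|\lessapprox\delta\qquad(X\in\mathcal C,\ t\in I).$$
*Moreover, $|\partial_y^j\varphi|\le\delta^{-3j\gamma}$ for $j=1,2$ on a parallelogram containing the graphs of these $y_X$ over $I$.*

*Proof that Theorem 4 implies Theorem 3.* Suppose Theorem 3 fails. Split $P_\delta$ into sectors and dualize. We obtain functions $|f(\theta,\cdot)|\le1$, with Fourier support in a narrow sector of the annulus, for which $\int f\,d\rho_\theta$ is nonnegative and has average $\gtrapprox\|m\|$. By the decay of the kernel, $|f|\gtrapprox1$ at a point implies $\rho_\theta*\omega_\delta\gtrapprox\delta^{s-2-c}$ there. Fix $\gamma$ small in terms of $s,c,\Phi$.

*Fibres.* For each $\delta$-cube of parameters, with centre $\theta$, call the preimages of $\delta$-squares under $\Phi_\theta$ fibres. Outside a negligible set, the pairs $(\theta,x)$ with $|f|\gtrapprox1$ lie in fibres of mass $\gtrapprox\delta^{s-c}$.

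From each such fibre, repeatedly remove the part lying in a dyadic cube of side $r\ge\delta$ that maximizes $\text{mass}/r^{c/2}$. Stop when the remainder is negligible. Each piece has mass $\mu\gtrapprox\delta^{s-c/2}$, and gives proportion $\lesssim\kappa^{c/2}$ to each cube of side $\kappa r\ge\delta$. Since $\mu\lesssim r^s$, we have $\delta':=\delta/r\lessapprox\delta^{c/(2s)}$.

*Random curves.* Let $\theta(t)=\sum_{j=0}^M\theta_jt^j$ for $t\in J_0=[0,\delta^\gamma]$. Here the $\theta_j$ are independent and uniform in suitable balls, and $M=4nj_0$. Choose coordinates $(y,z)$ by a small random rotation of a system in which the sector lies along the $z$-axis.

For a large set of choices and of $x$, the average of $f$ along the curve is $\gtrapprox1$ in modulus. The averages over dyadic subintervals form a bounded martingale. Stop it when its component in the direction of the full average drops by half. This gives a large set of $(x,t)$ satisfying (a). On this set $|f|\gtrapprox1$, by Lebesgue differentiation. Pigeonhole $r$ and $\mu$.

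Consider two points of one piece at distance $u\ge C\delta$. By (2.1), their slopes $y'(t)$ differ by at most $\kappa r$ with probability $\lesssim(\kappa r/u)^{1/2}$. Markov's inequality therefore lets us assume that the slopes in each piece, divided by $r$, are non-concentrated with exponent $\beta_0=c/2$ down to scale $\delta'$.

We may also assume that
$$\sup_{t\in I}|\det(L_{\theta(t),x}|_W)|\ge\delta^{C_0\gamma}\quad\text{for all }x,\ W\text{ and dyadic }|I|\ge\delta^{3\gamma},\tag{2.3}$$
where $C_0$ depends only on $\Phi$. Indeed, the values of $\theta(t)$ at $M+1$ equally spaced points of $I$ have joint density $\lesssim\delta^{-C_M\gamma}$. By (2.2), the determinant is at most $2\kappa$ at all of them with probability $\lesssim\delta^{-C_M\gamma}\kappa^{(M+1)/j_0}$. Sum over $I$ and over a net of $O(\kappa^{-3n})$ pairs $(x,W)$.

*Applying Theorem 4.* Fix a curve, the coordinates, and an $r$-cube $Q$ in which the surviving set is large. Rescale $Q$ to unit size. Replace the curves by Taylor polynomials on $J_0$, with error $(\delta')^{10}$. Add to $y$ an independent uniform constant of size $(\delta')^{1+o(1)}$, small enough to preserve (a).

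At each time a $\delta'$-square meets $O(1)$ pieces, and $O(m(Q)/\mu)$ squares meet a piece. So, after discarding light voxels, (b) holds at scale $\delta'$ with $d_0=\mu/(m(Q)\delta'^2)$. Theorem 4 gives a set $\mathcal C\subset Q$ with
$$m(\mathcal C)\gtrapprox\delta^{4\gamma}\mu/\delta'.\tag{2.4}$$

*The contradiction.* Work in rescaled coordinates. For $x,x+v\in\mathcal C$ and $t\in I$, Taylor's formula gives
$$|(-\partial_y\varphi,1)L_{\theta(t),x}v|\le\delta^{-7\gamma}(\delta'+|v|^2).$$
Put $C_1=C_0+10$. Suppose two chords of $\mathcal C$ from $x$ have lengths in $[\delta'\delta^{-C_1\gamma},\delta^{C_1\gamma}]$. By (2.3), the lines they span make an angle at most $\delta^\gamma$.

In a ball of diameter $\delta^{C_1\gamma}$, compare any chord with a fixed one through a third chord joining their endpoints. It follows that all chords of a $\delta'\delta^{-C_1\gamma}$-separated subset are nearly parallel. Hence $\mathcal C$ is covered by $\delta^{-C\gamma}/\delta'$ balls of original radius $\delta$, with $C$ independent of $\gamma$.

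Thus $m(\mathcal C)\lesssim\delta^{s-C\gamma}/\delta'$. For small $\gamma$, this contradicts (2.4) and $\mu\gtrapprox\delta^{s-c/2}$. ∎

## 3. Proof of Theorem 4

Constants $C,c$ now depend only on $\gamma,\beta_0,n_0$. Put $\beta=\gamma\beta_0/100$ and $n_1=\lceil2/\gamma\rceil$. We often use that a polynomial of bounded degree grows by at most $H^C$ when its domain is dilated by $H$.

### 3.1. Systems of surfaces

A *label* is a function of $(X,t)$ with $\delta^{-O(1)}$ values. The voxel coordinates are labels, denoted by $t,y,z$.

Given boundedly many labels, we pigeonhole and delete light classes. This refines any large set $G$ so that, for each tuple of labels, all nonempty classes have the same measure up to $\approx$. We may also arrange that a curve occurring in $G$ over a dyadic interval, of any length in use, occurs there for a large set of times. We make these refinements silently.

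Let $\langle U|V\rangle$ be the number of values of $U$ on a class of $V$. Up to $\approx$, it is unchanged by further large refinements, and
$$\langle U,V|W\rangle\approx\langle U|V,W\rangle\langle V|W\rangle,\qquad\langle U|V,W\rangle\lessapprox\langle U|W\rangle.$$

A *window* of size $(\tau,\ell)$ consists of:

- a dyadic interval $I$ of length $\tau$, with left endpoint $t_I$;
- a dyadic interval of length $\ell$ for the *slope* $y_X'(t_I)$;
- a dyadic interval of length $\tau\ell$ for $y_X(t_I)$.

We identify a window with a parallelogram containing the corresponding graphs. All windows used will have $\tau/\ell\le\delta^\gamma$. So, when the parallelogram is normalized to unit size, the graphs are lines up to $O(\delta^\gamma)$.

**Definition.** A *$(\tau,\ell,D)$-system* is a large set $G\subset G_0$ together with a label, the *block*, depending only on $X$ and the $\tau$-interval $I\ni t$. A block specifies a window of size $(\tau,\ell)$ containing $X$, and a polynomial $\varphi$ of bounded degree with $|z_X-\varphi(\cdot,y_X)|\lessapprox\delta$ on $I$. The classes of (voxel, block) are called *atoms*. They must have measure $\gtrapprox D|V|$.

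The system is *regular* if $\deg\varphi\le n_1$, if $|\varphi|\lessapprox1$ on the window, and if each atom gives proportion $\lessapprox r^\beta$ to every interval of slopes of length $r\ell\ge\delta^4$.

The following operation will be called *rebuilding*. Suppose a label depends only on $X$ and a dyadic $J\ni t$. Suppose it specifies a window of size $(|J|,\ell')$ and a polynomial $\psi$ with $|z_X-\psi(\cdot,y_X)|\le M\delta$ on $J$, and that each atom meets $\lessapprox M$ of its classes. Round the polynomial $z_X-\psi(\cdot,y_X)$ to accuracy $\delta$ and add it to $\psi$. This gives a $(|J|,\ell',M^{-C}D)$-system.

**Lemma 1.** *A $(\tau,\ell,D)$-system with $D\ge\delta^{\gamma\beta_0/5}d_0$ can be refined to a regular $(\tau,r\ell,r^\beta D)$-system, with $r\le1$ and $r\ell\ge\delta^{\gamma/2}$. The polynomials change by $\lessapprox\delta$ on the new windows.*

*Proof.* From each atom, repeatedly remove the pairs whose slope lies in a dyadic interval of length $r\ell\ge\delta^4$ that maximizes $\text{measure}/r^\beta$. Stop when the remainder is negligible, and pigeonhole $r$. Each piece has measure $\gtrapprox r^\beta D|V|$ and the required non-concentration. Hypothesis (b) gives $r^\beta D\lessapprox d_0(r\ell+\tau)^{\beta_0}$, so $r\ell\ge\delta^{\gamma/2}$. Subdivide the windows accordingly. Each piece meets $O(1)$ new windows.

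Now normalize a new window, with the origin in one of its voxels. Put $\vartheta=\tau/(r\ell)$. The curves through that voxel have the form
$$y=O(\delta^2)+pt+\sum_{j\ge2}O(\vartheta^{j-1})t^j.$$
Among them are $\deg\varphi+1$ curves with slopes $\gtrapprox1$ apart.

Let $a_j$ be the size of the homogeneous part of $\varphi$ of degree $j$. The coefficient of $t^j$ in $z_X$ is $O(\tau^j)$. Comparing coefficients and interpolating in $p$ gives
$$a_j\lessapprox\delta+\vartheta^j+\sum_{1\le i<j}\vartheta^{j-i}a_i+\delta^2\max_ia_i.$$
Hence $a_j\lessapprox\delta+\vartheta^j$. We may therefore discard the terms of degree above $n_1$. ∎

In the next four lemmas the system is regular.

**Lemma 2.** *(i) Let $\psi$ have bounded degree and oscillation $\sigma$ on a window. For $\kappa\ge\delta^\gamma$, the proportion of an atom on which $\psi(\cdot,y_X)$ has oscillation at most $\kappa\sigma$ on $I$ is $\lessapprox\kappa^c$.*

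*(ii) Let $W$ be a label that depends only on $X$ and $J\ni t$ and specifies a window of size $(|J|,\ell)$. If each atom meets $\lessapprox1$ classes of $W$, then $\langle y|t,W\rangle\approx|J|\ell\delta^{-4}$.*

*Proof.* (i) Expand $\psi$ at the voxel. Some homogeneous part $\psi_j$ with $j\ge1$ has size $\gtrsim\sigma$, while the curves in question satisfy $|\psi_j(1,p)|\lesssim\kappa\sigma$. This confines $p$ to $O(1)$ intervals of length $O(\kappa^{1/j})$.

(ii) This is Kaufman's argument. Let $\mathcal W$ be the set of curves in a class, and put $Y=\langle y|t,W\rangle$. Count the quadruples $(X,t,X',t')$ with the same labels $(t,y,W)$ and with slopes $\gtrapprox\ell$ apart.

By non-concentration, their measure is $\gtrapprox|J|\delta^4m(\mathcal W)^2/Y$. Two such graphs are within $O(\delta^4)$ for a time $\lessapprox\delta^4/\ell$, so the measure is also $\lessapprox\delta^8m(\mathcal W)^2/\ell$. This bounds $Y$ below. The upper bound is trivial. ∎

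Part (ii) holds with any positive exponent in place of $\beta$.

### 3.2. Averages along curves and along surfaces

Fix a smooth compactly supported $\chi\ge0$ of integral $1$, and define
$$h^{\psi,\varrho}(t,y,z)=\int h\big(t,y+u,z+\psi(t,y+u)-\psi(t,y)\big)\,\varrho^{-1}\chi(u/\varrho)\,du.$$

**Lemma 3.** *Let $\mathcal C$ be the set of curves in a block over $I$, and let $1\le H\le\delta^{-\gamma/10}$. Let $J$ have length in $[\tau,H\tau]$ and lie within $H\tau$ of $I$. Let $\psi$ have bounded degree, with $|z_X-\psi(\cdot,y_X)|\le H\delta$ on $J$ for $X\in\mathcal C$, and with $|\partial_y\psi|\le\delta^{-3}$ on the $H$-dilated window. If $|\partial_y^i\partial_z^jh|\lessapprox\delta^{-4i-j}$ for all $i,j$, then*
$$\int_{\mathcal C}|A_J(h-h^{\psi,\tau\ell/\Xi})|\,dm\lessapprox H^C\Xi^{-c}m(\mathcal C).$$

*Proof.* Let $r\ge\delta^4/(\tau\ell)$, and consider a ball of radius $r\tau\ell$ for $y_X$ in $L^\infty(I)$. By Lemma 2(ii), it meets a proportion $\lessapprox r$ of the atoms of the block. Within each atom it takes a proportion $\lessapprox r^\beta$. So its relative measure is $\lessapprox r^{1+\beta}$.

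Normalize the window. Fix a polynomial $\lambda(t)=O(H\delta)$ and put $g(t,y)=h(t,y,\psi(t,y)+\lambda(t))$. By (B.1) and the ball estimate, the part of $g$ with $y$-frequency $\sim\xi\ge1$ has averages along the graphs whose mean modulus is $\lessapprox H^C\xi^{-c}$. Frequencies beyond $\delta^{-o(1)}\tau\ell\delta^{-4}$ are negligible, by smoothness.

Subtracting the smoothed function multiplies each frequency piece by $O(\min\{1,\xi/\Xi\})$. Summing proves the estimate for fixed $\lambda$. It also holds for derivatives in the coefficients of $\lambda/\delta$. Sobolev embedding in these finitely many coefficients allows $\lambda=z_X-\psi(\cdot,y_X)$. ∎

**Lemma 4.** *Let $1\le H\le\delta^{-c\gamma}$. For each dyadic $J$ of length $H\tau$, fix a dyadic $I(J)\subset J$ of length $\tau$. Suppose that on a large set of pairs $(X,t)$ with $t\in J$, the curve $X$ belongs to a block over $I(J)$. Let $\varphi_J$ be the polynomial of that block. After refinement, the pairs with a given voxel and window have $\lessapprox H^C$ different polynomials $\varphi_J$, up to errors $O(\delta)$ on that window.*

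*Proof.* Fix an interval of slopes. Let $E$ be the union of the voxels that occur, and let $h$ be a standard smooth majorant of $\mathbf 1_E$, band-limited in $z$. For $I\ni t$, both $|A_If(X)|$ and $A_Ih(X)$ are $\gtrapprox1$. Take $\Xi=H^C\delta^{-\epsilon}$ and $\varrho=\tau\ell/\Xi$. By Lemma 3, for most pairs the same bounds hold for $f^{\varphi_J,\varrho}$ and $h^{\varphi_J,\varrho}$.

Cover the plane over $I$ by $\tau\times\varrho$ parallelograms, using $\Xi$ different slopes. Normalize one of them to unit size, and measure $z$ in units of $\delta$. The smoothed averages become integrals, against bounded smooth weights, over the graph of
$$P(t,y)=\varphi_J(t,y)+z_X(t)-\varphi_J(t,y_X(t)).$$
We count the unit cubes of polynomials $P$ on which both integrals are $\gtrapprox1$.

Decompose $h$ into pieces of $z$-frequency $\sim1/L$, where $1\le L\le\delta^{-2}$. The remainder is $O(\delta)$. By (B.2), the polynomials in question lie in $\lessapprox L^{-1}\|h\|_p^p$ cubes of side $L$, for each of the logarithmically many $L$.

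The graphs belonging to one such cube lie in a slab of thickness $O(L)$. Localize $f$ to this slab and apply (B.2) at frequency $1$. Only $\lessapprox L$ unit cubes in the $L$-cube can have a large $f$-integral. So there are $\lessapprox\|h\|_p^p$ unit cubes in total, with the norm taken over a bounded dilate of the parallelogram.

Each unit cube accounts for $(H\Xi)^C$ polynomials $\varphi_J$, and for the voxels in a slab of thickness $O(1)$. Summing over parallelograms, the number of pairs (voxel, $\varphi_J$) is $\lessapprox(H\Xi)^C$ times the number of voxels in $E$. Sum over the slope intervals and let $\epsilon\to0$. ∎

With $H=1$, Lemma 4 says that the voxel and window determine $\varphi$ up to $\lessapprox1$ choices.

**Lemma 5.** *Let $H\le\delta^{-c\gamma}$ be a fixed positive power of $\delta^{-1}$. After refinement, there is a polynomial $\varphi_J$, depending only on $X$ and the $H\tau$-interval $J\ni t$, such that $|\varphi_J-\varphi|\le H^C\delta$ on the window of $(X,t)$.*

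*Proof.* By Cauchy–Schwarz and averaging, we can choose $I(J)$ so that Lemma 4 applies. A typical pair then shares $\varphi_J$, up to $O(\delta)$, with a proportion $\gtrapprox H^{-C}$ of its atom. Along all these curves, $|\varphi_J-\varphi|\le H^C\delta$. Apply Lemma 2(i). ∎

For $\ell'\le\ell$ and $\Lambda\ge H^{C_1}$, with $C_1$ large, define the label $\mathcal W(H,\ell',\Lambda)$. It consists of the window of size $(H\tau,\ell')$ containing $X$, and of $\varphi_J$ rounded to accuracy $\Lambda\delta$ on that window. It depends only on $(X,J)$. Its curves lie within $O(\Lambda\delta)$ of the rounded surface. The part of an atom with slopes in an interval of length $\ell'$ meets $O(1)$ of its classes.

### 3.3. Lengthening the surfaces

We choose $\eta'\gg\eta_1\gg\eta\gg\kappa>0$, in this order. Put $K=\delta^{-\kappa}$ and $\Theta=K^{C_3}$, where $C_3$ is large and independent of these four parameters. A *column* is a dyadic stack of $\Theta$ voxels in the $z$-direction.

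Let $(X,t)$ have block data $(I,\varphi)$, and let $X'$ pass through its column. Put
$$\lambda=z_{X'}-z_X-\varphi(\cdot,y_{X'})+\varphi(\cdot,y_X).$$
We say that $X'$ is

- *near* if $|y_{X'}'(t)-y_X'(t)|\le2\ell$ and $\operatorname{osc}_I\lambda\le\Theta^2\delta$;
- *very near* if $|y_{X'}'(t)-y_X'(t)|\le\Theta^{-2}\ell$ and $\operatorname{osc}_I\lambda\le\Theta^{-1}\delta$.

The system has *count at most $N$* if, for every $(X,t)\in G$, at most $N$ voxels of its column contain a pair $(X',t')\in G$ with $X'$ near.

**Proposition 1.** *Consider a regular $(\tau,\ell,D)$-system with $\tau\le\delta^{2\gamma}$, $D\ge\delta^{\gamma\beta_0/6}d_0$, and count at most $N$. There is a regular $(\tau_1,\ell_1,D_1)$-system, with $\ell_1\le\ell$, satisfying one of the following.*

- *(A) $\tau_1=\Theta^4\tau$, $D_1\ge\Theta^{-C}(\ell_1/\ell)^\beta D$, and the count is at most $K^{-\eta}N$.*
- *(B) $\tau_1=k\tau$ for some $k\in\{K,K^{\eta'}\}$, $D_1\ge k^{-C\eta'}(\ell_1/\ell)^\beta D$, and the count is at most $N$.*

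*Proof.* Suppose first that, in some large subset of $G$, every pair sees very near curves in at most $K^{-\eta}N$ voxels. Take the label $\mathcal W(\Theta^4,\ell,\Theta^{4C_1})$ and subdivide its windows to slope length $\ell\Theta^{-C}$. Rebuild and apply Lemma 1.

A curve that is near in the new system is very near in the old one. Indeed, restricting to $I$ divides the oscillation of $\lambda$ by about $\Theta^4$. Changing the polynomial alters $\lambda$ by $O(\Theta^{-2}\delta)$, because the slopes are so close. This gives (A).

From now on, assume that no such subset exists. For each of the two values of $k$, put
$$\Lambda_k=k^{C_1},\qquad W_k=\mathcal W(k,\ell,\Lambda_k),$$
and let $\varphi_W$ denote the rounded polynomial of a class.

**Claim.** *In every large subset of $G$ there are a value of $k$, a class of $W_k$, and a polynomial $\varphi'$ of bounded degree with $|\varphi'|\le K^C\delta$ on its window, such that*
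$$\operatorname{osc}_J\big(z_X-(\varphi_W+\varphi')(\cdot,y_X)\big)\le k^{C\eta'}\delta\tag{3.1}$$
*on a proportion at least $k^{-C\eta'}$ of the class.*

To deduce (B), treat each $k$ separately. From each class of $W_k$, remove families of the form (3.1) for as long as one has measure at least $k^{-2C\eta'}$ times that of the original class. At most $k^{2C\eta'}$ families are removed from a class. By the Claim, one of the two values of $k$ removes at least a third of $G$.

Label each removed family further by the value of the function in (3.1), rounded to accuracy $k^{C\eta'}\delta$. Rebuild and apply Lemma 1. A curve that is now near had oscillation $O(\Theta^2\delta/k+K^C\delta)\le\Theta^2\delta$ in the old system. So the count remains at most $N$, and (B) follows.

It remains to prove the Claim. Rename the large subset $G$.

**Step 1: nearby surfaces are almost translates.** Let $Z$ be the column label. Let $F$ record three things:

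- $\varphi$ modulo constants, rounded to accuracy $\delta$;
- the slope, to accuracy $\Theta^{-2}\ell$;
- the difference between $z_X$ and the rounded surface along $y_X$, modulo constants, to accuracy $\Theta^{-1}\delta$.

We show that
$$\langle z|t,y,Z,F\rangle\gtrapprox K^{-C\eta}N.\tag{3.2}$$

By our assumption, most pairs see very near curves in more than $K^{-\eta}N$ voxels. Fix an atom. All voxels so seen by its members are among the at most $N$ counted by any one member. By Lemma 4, they carry $\lessapprox N$ relevant polynomials $\tilde\varphi$.

Call $\tilde\varphi$ incompatible if the oscillation $\sigma$ of $\tilde\varphi-\varphi$ on the window exceeds $K^{C_4\eta}\delta$. Suppose a curve on $\tilde\varphi$ is very near $X$. Then $\tilde\varphi-\varphi$ has oscillation $\lessapprox\delta+\Theta^{-2}\sigma$ along $X$. For a fixed incompatible $\tilde\varphi$ and large $C_4$, Lemma 2(i) limits this to a proportion $\lessapprox K^{-2\eta}$ of the atom.

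Hence some pair sees very near curves with compatible polynomials in at least $K^{-\eta}N/2$ voxels. These curves have $\lessapprox K^{C\eta}$ values of $F$. This proves (3.2).

**Step 2: parallel families fill the window.** Let $Z'$ record $z$ to accuracy $\Lambda'\delta$, where $\Lambda'=\Lambda_{K^{\eta'}}$, and put $n'=\langle z|t,y,Z',F\rangle$. We distinguish two cases.

- *Case 1:* $n'\ge(\Lambda')^{1-\eta_1}$. Take $k=K^{\eta'}$.
- *Case 2:* $n'<(\Lambda')^{1-\eta_1}$. Take $k=K$.

Write $W=W_k$ and $R=k^{C_2}$, with $C_2$ large.

Split every atom into $R$ slope intervals and discard the light parts. Repeat the selection in Lemma 1 with exponent $\beta/2$. A selected part has slope length $\ell_2=r\ell/R$, and its proportion of the atom is both $\gtrapprox R^{-1}r^{\beta/2}$ and $\lessapprox(r/R)^\beta$. So, after pigeonholing, $\ell R^{-C}\le\ell_2\le\ell/R$.

Let $p_2$ record the slope to accuracy $\ell_2$. Put
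$$H=k\ell/\ell_2,\qquad W'=\mathcal W(H,\ell_2,H^{C_1}),\qquad U=\mathcal W(k,\ell,\Theta).$$
The windows of $W$, $W'$ and $U$ all have width $k\tau\ell$. With $Y=k\tau\ell\delta^{-4}$, Lemma 2(ii) gives
$$\langle y|t,W\rangle\approx\langle y|t,W'\rangle\approx Y.$$
For $C_3$ large, $(t,W')$ determines $(U,p_2)$ up to $O(1)$ choices. Therefore $\langle y|t,U,p_2\rangle\approx Y$.

Curves with the same $(t,y,U)$ are near one another and occupy $O(1)$ columns. So $\langle z|t,y,U\rangle\lessapprox N$. Given $(t,y,F)$, the labels $U$ and $Z$ determine each other up to $\lessapprox1$ choices, and $p_2$ is also determined up to $O(1)$ choices. Thus (3.2) gives
$$\begin{aligned}\langle z|t,y,U,F\rangle&\gtrapprox K^{-C\eta}\langle z|t,y,U\rangle,\\ \langle y,z|t,U,p_2\rangle&\gtrapprox K^{-C\eta}\langle y,z|t,U\rangle.\end{aligned}\tag{3.3}$$

By Lemma 4, $(t,y,z,U)$ determines $W$ and $Z'$ up to $\lessapprox1$ choices. Also, $W$ determines $U$ up to $O(1)$ choices. The chain rule therefore preserves (3.3) when $U$ is replaced by $W$ or by $(W,Z')$. We obtain
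$$\langle y|t,W,p_2\rangle\gtrapprox K^{-C\eta}Y,\tag{3.4}$$
$$n_q:=\langle z|t,y,W,F\rangle\gtrapprox K^{-C\eta}\langle z|t,y,W\rangle,\tag{3.5}$$
$$\langle z|t,y,W,Z'\rangle\lessapprox K^{C\eta}n'.\tag{3.6}$$

**Step 3: a function to test.** For each class of $W$, normalize its window and use the vertical coordinate $\lambda=(z-\varphi_W)/\delta$. We construct a bounded function $h$ such that
$$|A_Jh(X)|\gtrapprox1\ \text{ on the class},\qquad\|h\|_2^2\lessapprox\max\{K^{C\eta},(\Lambda')^{\eta_1}\}\,n_q.\tag{3.7}$$

*Case 1.* Multiply $f$ by a smooth cutoff to $|\lambda|\lesssim\Lambda'$. Hypothesis (a) gives the first bound. The second holds because $n_q\approx n'$. Up to a negligible error, $h$ has vertical frequency $\sim1$.

*Case 2.* Let $h_0$ be a smooth majorant of the voxels of the class, band-limited in $z$. Then $A_Jh_0(X)\gtrapprox1$. Let $h$ be $h_0$ minus its part of vertical frequency $\lesssim1/\Lambda'$. By (3.6), the subtracted part is $\lessapprox(\Lambda')^{-\eta_1/2}$, so the first bound holds. The second follows from (3.5). The vertical frequencies satisfy $1/\Lambda'\lesssim|\xi|\lesssim1$.

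Apply Lemma 3 with $\psi=\varphi_W$ and $\Xi=\Lambda_k^C$, and discard the exceptional curves. We may then replace $h$ by its smoothing $u$, while keeping (3.7). For large $C_2$, we have $|\partial_yu|\le R^{1/2}$ and $|\partial_\lambda u|\lessapprox1$.

**Step 4: Plancherel and the inverse theorem.** Fix a class. Its curves have the form
$$y=A+pt+O(\delta^\gamma),\qquad\lambda=q+\Psi(t),\qquad0\le t\le1,$$
where $\Psi(0)=0$ and $\Psi$ has bounded degree and coefficients at most $R^{1/2}$. Take the distribution of $(p,A,\Psi)$ on the class. Round $p$ to the $1/R$-grid, and replace $A$ by a uniform point of its grid interval. Call the result $\nu$.

The slopes are non-concentrated with exponent $\beta$, by regularity. By (3.4), the conditional density of $A$ given $p$ is $\lessapprox K^{C\eta}$.

Curves with the same $(t,y,W,F)$ have almost the same $(p,A,\Psi)$, and have $\approx n_q$ separated values of $q$. The derivative bounds on $u$ therefore give, on the support of $\nu$,
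$$\int\Big|\int_0^1u(t,A+pt,q+\Psi(t))\,dt\Big|^2dq\gtrapprox n_q.$$
Integrate against $\nu$, apply Plancherel in $q$, and compare with (3.7). We find a frequency $\xi$ in the range of Step 3 for which $g(t,y)=\hat u(t,y,\xi)$ is nonzero and
$$\int\Big|\int_0^1g(t,A+pt)e(\xi\Psi(t))\,dt\Big|^2d\nu\ge R^{-\eta_0}\|g\|_2^2.$$
Here $\eta_0$ can be made as small as we wish by the choice of $\eta_1$ and $\eta$.

Apply Proposition 2 of Appendix A to $\xi\Psi$, with loss $R^{\eta'}$ in the conclusion, and divide by $\xi$. In either case $R^{\eta'}/|\xi|\le k^{C\eta'}$. Rounding $p,A$ and straightening the curves contribute errors of no larger order. This proves the Claim, and the proposition. ∎

### 3.4. The iteration

Start with $\tau=\delta$, $\ell=1$ and constant polynomials. By (b), this is a system with $D=d_0$. Apply Lemma 1. The count is at most $\Theta$.

Now apply Proposition 1 until $\tau\ge\delta^{2\gamma}$. The number of steps is bounded independently of $\delta$. The count is always at least $1$, so alternative (A) occurs at most $C_3/\eta$ times. Throughout the iteration,
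$$D\ge\delta^{C\eta'+C\kappa/\eta}\,\ell^\beta d_0.$$
For small enough parameters, this keeps the hypotheses of Lemma 1 and Proposition 1 valid. It also keeps $\tau/\ell\le\delta^\gamma$ for every window used.

At the end, take any block. By Lemma 2(ii), its curves have measure $\gtrapprox D\delta\tau\ell$, which exceeds $\delta^{1+4\gamma}d_0$. The derivative bounds follow from $|\varphi|\lessapprox1$ on a window of width $\tau\ell\ge\delta^{5\gamma/2}$. This proves Theorem 4. ∎

## Appendix A. An inverse theorem for polynomial phases

In this appendix $R\to\infty$, and $\lessapprox$ allows factors $R^{o(1)}$. We write $a\equiv b$ when $|a-b|\lessapprox1$, coefficientwise for polynomials. *Dense* means of measure $\gtrapprox1$.

**Proposition 2.** *Fix $\beta>0$ and $E\ge1$. Let $\nu$ be a probability measure on triples $(p,A,\Psi)$, where $p$ lies in a finite subset of $[0,1]$, $|A|\lesssim1$, and $\Psi$ is a polynomial of degree at most $E$ with $\Psi(0)=0$ and coefficients at most $R$. Assume that:*

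- *$\nu(|p-p_0|\le r)\lessapprox r^\beta$ for all $p_0$ and $r\ge1/R$;*
- *given $p$, the variable $A$ has density $\lessapprox1$;*
- *given $p$ and the $1/R$-grid interval containing $A$, the variables $A$ and $\Psi$ are independent.*

*Put $Tg=\int_0^1g(t,A+pt)e(\Psi(t))\,dt$. If $\|Tg\|_{L^2(\nu)}\gtrapprox\|g\|_2>0$, there is a polynomial $\varphi$ of degree $O_E(1)$, with coefficients $\lessapprox R$, such that*
$$\Psi(t)\equiv\varphi(t,A+pt)-\varphi(0,A)\quad\text{on a $\nu$-dense set.}$$

By the usual argument with sequences, for every $\eta'>0$ there is $\eta_0>0$ such that losses $R^{\eta_0}$ in the hypotheses give losses $R^{\eta'}$ in the conclusion.

We use the Balog–Szemerédi–Gowers theorem and the Plünnecke–Ruzsa inequalities for covering numbers [17], as well as the inequalities of Remez and van der Corput. The last implies:

**(O)** A bounded function on a bounded interval has correlation $\gtrapprox1$ with only $\lessapprox1$ polynomial phases of bounded degree, up to constants and $\equiv$.

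We also use the following theorem of Orponen, de Saxcé and Shmerkin [13], which sharpens a theorem of Bourgain [1].

**Theorem A.** *If $0<\sigma\le1$, $j\ge2$ and $j\sigma>1$, there are $\epsilon,c>0$ such that the following holds for large $|\xi|$. If the probability measures $\mu_1,\dots,\mu_j$ on $[-1,1]$, smoothed at scale $1/|\xi|$, have $\sigma$-energy at most $|\xi|^\epsilon$, then*
$$\Big|\int e(\xi x_1\cdots x_j)\,d\mu_1\cdots d\mu_j\Big|\le|\xi|^{-c}.$$

It has the following consequence.

**(C)** Suppose a set of numbers of size $\lessapprox1$ supports a probability measure giving mass $\lessapprox r^\beta$ to intervals of length $r\ge1/R$. For fixed $\epsilon>0$, every $|x|\le R^{-\epsilon}$ is within $1/R$ of a bounded sum of signed products of its elements, with boundedly many factors.

To see this, take a high additive convolution power of the symmetrized product measure, and smooth it at scale $1/R$ with a positive definite bump. At $x$, the frequencies below $R^{\epsilon/2}$ contribute $\gtrsim1$ to its density. By Theorem A, the others are negligible.

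### A.1. Coherent families

A *family* consists of a dense set $S$ of pairs $(p,A)$ and polynomials
$$\Psi_{p,A}(t)=\sum_{j=1}^EB_j(p,A)t^j,\qquad|B_j|\lessapprox R,$$
which are constant on grid intervals in $A$. It is *coherent* if there is a *witness* $|g|\le1$, with bounded support, such that
$$\Big|\int g(t,A+pt)e(\Psi_{p,A}(t))\,dt\Big|\gtrapprox1\quad\text{on }S.$$
A coefficient $B_j$ is *tame* if, for each $p$, it is $\equiv$ a polynomial in $A$ of bounded degree.

We first reduce Proposition 2 to coherent families. Normalize $\|g\|_2=1$. For a weight $c$, write $T^*c$ as the average over $p$ of functions $g_{c,p}$. These satisfy
$$\|g_{c,p}\|_2\lessapprox\|c\|_{L^2(\nu_p)},\qquad|\langle g_{c,p},g_{c,p'}\rangle|\lessapprox|p-p'|^{-1}\|c\|_{L^1(\nu_p)}\|c\|_{L^1(\nu_{p'})}.$$
Take $c=Tg$. Pairs $p,p'$ that are too close contribute negligibly, so $\|Tg\|_{L^1(\nu)}\gtrapprox1$.

Then $g_1=T^*(Tg/|Tg|)$ satisfies $|g_1|\lessapprox1$, and $|Tg_1|\gtrapprox1$ on a dense set. By (O), on each line the corresponding $\Psi$ form $\lessapprox1$ clusters. Choose one $\Psi$ at random for each $p$ and grid interval. This gives a coherent family, each of whose members represents a cluster of conditional mass $\gtrapprox1$. Keep only the $A$ at which the conditional density is $\gtrapprox1$.

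We record two elementary facts.

**(P1)** Coherence survives, on a dense subset, when $\Psi$ is replaced by any $\Psi'\equiv\Psi$. Expand $e(\Psi-\Psi')$, times a cutoff, in characters. Pigeonhole one character and absorb it into $g$.

**(P2)** Put $g_p=c_p(A)e(-\Psi_{p,A}(t))\chi(t)$, where $A=y-pt$. Here $\chi$ is a smooth cutoff equal to $1$ on the $t$-support of $g$, and $c_p$ is the phase of the correlation on $S$ and zero elsewhere. Cauchy–Schwarz gives $|\langle g_p,g_{p'}\rangle|\gtrapprox1$ for a dense set of pairs with $|p-p'|\gtrapprox1$. In particular, some $g_{p_0}$ is a witness for a dense subfamily. Expanding the cutoff in characters gives
$$\Big|\iint c(A)c'(A')e\big(\Psi_{p,A}(t)-\Psi_{p',A'}(t)\big)\,dA\,dA'\Big|\gtrapprox1,\qquad t=\frac{A'-A}{p-p'}.\tag{A.1}$$
Here $c,c'$ are $\bar c_p,c_{p'}$ times characters of frequency $\lessapprox1$.

**Lemma 6.** *If all coefficients of a coherent family are tame, the conclusion of Proposition 2 holds on a dense subset.*

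*Proof.* By (P1), assume that $\Psi_{p,A}(t)=\Phi_p(t,y)$ is a polynomial. Fix a popular $p'$ in (A.1), and write
$$\Phi_p-\Phi_{p'}=a(A)+a'(A')+M(A,A'),$$
where $M$ contains only mixed monomials. Two applications of Cauchy–Schwarz, followed by van der Corput, give $M\equiv0$.

Thus $c_{p'}$ correlates with a phase $\equiv a'$. By (O), $a'$ is the same for a dense set of $p$, up to constants and $\equiv$. Take $\varphi=\Phi_{p'}+a'(y-p't)$, and remove its constant term. Remez's inequality, applied along two separated directions, bounds its coefficients. ∎

### A.2. The linear coefficient

**Lemma 7.** *If a coherent family has tame $B_j$ for all $j\ge2$, then $B_1$ is tame on a dense subset.*

*Proof.* By (P1), write $\Psi=\Phi_p+tB_p(A)$, with $\Phi_p$ a polynomial. Put $\Delta=p-p'$. Up to functions of one variable, the phase in (A.1) is
$$\Delta^{-1}\big(A'B_p(A)+AB_{p'}(A')\big)+G(A,A'),$$
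where $G$ is a polynomial. Take two differences in each variable, by repeated Cauchy–Schwarz. Only $G$ survives, and van der Corput gives $\partial_A^2\partial_{A'}^2G\equiv0$. Hence (A.1) holds with the phase
$$\Delta^{-1}\big(A'(B_p+a)(A)+A(B_{p'}+a')(A')\big),\tag{A.2}$$
where the polynomials $a,a'$ depend on $p,p'$.

*Additive structure.* Let $|\cdot|$ count cells of size $R^{-1}\times1$. For the graph $W$ of a function $B$ over $S_p$, put
$$\widehat W(v)=\int_{S_p}e(B(A)v_1+Av_2)\,dA.$$
Two applications of Cauchy–Schwarz to (A.2) show that the transform of the graph of $B_p+a$ is $\gtrapprox1$ at $u/\Delta$, for a dense proportion of the differences $u$ of the other graph.

The first coordinates of these differences fill a dense set. So the fourth moment of the transform over $|v_1|\lessapprox1$ is $\gtrapprox1$. Equivalently, $B_p+a$ has second difference $\equiv0$ on a dense set of additive quadruples.

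Absorb one such $a$ into $\Phi_p$ and apply Balog–Szemerédi–Gowers. After shrinking $S$, the graph $W_p$ of $B_p$ satisfies $|W_p+W_p|\lessapprox R$. Since $W_p$ occupies $\gtrapprox R$ columns, each bounded sumset of $W_p$ meets $\lessapprox1$ cells in any column.

Repeat the derivation of (A.2) for this family. The second differences of $B_p$ now take $\lessapprox1$ values. Hence the second differences of $a$ are $\equiv$ a constant on a dense set. By Remez, $a$ is $\equiv$ an affine function. The same holds for $a'$.

Consequently there are linear maps
$$M_{p,p'}(x,k)=\Delta^{-1}(x,\ k+\kappa_{p,p'}x),\qquad|\kappa_{p,p'}|\lessapprox R,$$
that send $\gtrapprox R$ cells of $W_{p'}-W_{p'}$ into the set where $|v_1|\lessapprox1$ and $|\widehat W_p|\gtrapprox1$. By Plancherel in $v_2$, that set has $\lessapprox R$ cells.

By Cauchy–Schwarz, two such images overlap in $\gtrapprox R$ cells, for a dense set of triples $(p,p',p'')$. Ruzsa's inequalities give
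$$|M_{p,p'}W_{p'}+M_{p,p''}W_{p''}|\lessapprox R.$$
Fix a popular pair with $|p'-p''|\gtrapprox1$, and put $W=W_{p'}$. Compare each $p$ with one fixed value, using Ruzsa's triangle inequality. We obtain
$$|W+MW|\lessapprox R\tag{A.3}$$
for a set of maps $M(x,k)=(\lambda x,\lambda k+\kappa x)$. Their diagonal entries $\lambda$ are a fixed multiple of $(p-p'')/(p-p')$, so they satisfy the hypothesis of (C).

*Removing the shear.* By Plünnecke–Ruzsa, (A.3) persists for bounded sums of signed products of these maps. Apply (C) with $\epsilon\to0$ slowly. We find $x_0\gtrapprox1$ such that, for every $|x|\le x_0$, one such map has entries $(\lambda,\kappa(x))$ with $|\lambda-x|\le1/R$.

A map satisfying (A.3) with $|\lambda|\lessapprox1/R$ has $|\kappa|\lessapprox1$, since otherwise $|W+MW|\gtrapprox R|\kappa|$. Therefore
$$\kappa(x+x')\equiv\kappa(x)+\kappa(x')$$
throughout the interval. Halving repeatedly and summing binary digits gives $\kappa(x)\equiv cx$ for some $c$.

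The square of the map for $x_0$ has shear $\equiv2cx_0^2$, whereas the map for $x_0^2$ has shear $\equiv cx_0^2$. So $c\equiv0$, and
$$|W+xW|\lessapprox R\quad\text{for all }|x|\le x_0.$$
This use of almost additive maps follows an idea from the sum-product theory of He and de Saxcé [7].

*The graph is a line.* By Ruzsa's covering lemma, $xW$ is covered by $\lessapprox1$ translates of $W-W$. So, for a dense set of pairs $w,w'\in W$, the point $x(w-w')$ lies in the cells of $H=2W-2W$ for a dense set of $x$.

Given two such differences $u_1,u_2$, the set $H+H$ contains a dense part of the parallelogram they span. The cells of $H+H$ have area $\lessapprox1$, so $|\det(u_1,u_2)|\lessapprox1$. Fix $u_1$ with first coordinate $\gtrapprox1$ in modulus, and fix a popular $w'$. A dense part of $W$ then lies within $\lessapprox1$ of a line. This holds for a dense set of $p'$, as required. ∎

### A.3. The higher coefficients

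We use differencing in the manner of Gowers [6].

**Lemma 8.** *If a coherent family has tame $B_j$ for all $j>i$, then all its coefficients are tame on a dense subset.*

*Proof.* We induct on $i$. The case $i=1$ is Lemma 7, so let $i\ge2$.

For $h=(h_t,h_y)$, put $g^h=g(\cdot+h)\bar g$ and $A'=A+h_y-ph_t$. The *derived family* has polynomials
$$\Psi_{p,A'}(t+h_t)-\Psi_{p,A}(t),$$
with the constant term removed. We keep one part of each grid interval, so that these are constant on it. Its coefficients above degree $i$ are tame. Up to tame terms, its coefficients of degrees $i$ and $i-1$ are
$$B_i(A')-B_i(A)\qquad\text{and}\qquad ih_tB_i(A')+B_{i-1}(A')-B_{i-1}(A).\tag{A.4}$$

By (P2), we may assume that the witness is a smooth cutoff in $t$ times a function which, on each line of slope $p_0$, is a constant multiple of a polynomial phase of degree at most $l$. We may also assume $|p-p_0|\gtrapprox1$. We induct on $l$.

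If $l=0$, the witness is a function of $y-p_0t$ times the cutoff. By (O), on a dense subset $\Psi_{p,A}(t)\equiv a(A+(p-p_0)t)-a(A)$ for a fixed polynomial $a$. So the family is tame there.

Let $l\ge1$, and apply Cauchy–Schwarz to $\int g\bar g_p$ in the direction $(1,p_0)$. For a dense set of $h$ in that direction, a dense part of the derived family has witness $g^h$, whose degree is $l-1$. By induction on $l$, a dense part of it is tame. Hence, for a dense set of triples $(p,A,A')$,
$$B_i(A')-B_i(A)\equiv\text{a polynomial in }A\text{ depending on }(p,A'-A).\tag{A.5}$$

Now let $h$ range over the whole plane. Put $G_A(t)=g(t,A+pt)e(\Psi_{p,A}(t))$. For each triple in (A.5),
$$\Big|\iint G_{A'}(t+h_t)\overline{G_A(t)}\,dt\,dh_t\Big|=\Big|\int G_{A'}\Big|\,\Big|\int G_A\Big|\gtrapprox1.$$
So, for a dense set of $h$, these triples contain a coherent derived family. Its coefficients of degree at least $i$ are tame.

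By induction on $i$, the second expression in (A.4) is $\equiv$ a polynomial in $A$, for a dense set of $(p,A,A',h_t)$. By Cauchy–Schwarz, choose two values of $h_t$ that are $\gtrapprox1$ apart, with the same $p$ and $A'-A$, and subtract. This shows that $B_i$ is tame on a dense subset. One more application of the induction on $i$ finishes the proof. ∎

Lemma 8 with $i=E$, followed by Lemma 6, proves Proposition 2.

## Appendix B. Smoothing along polynomial graphs

The following is the rank-one high-frequency estimate of Gan, Guo and Wang [5], written for general functions.

**Theorem B.** *Let $Tu(P)=\int_0^1u(t,P(t))\,dt$, where $P$ ranges over polynomials of degree at most $N$. If $p\ge N(N+1)$ and $u$ has frequency $\sim\xi\ge1$ in its second variable, then*
$$\|Tu\|_{L^p(|P|\le1)}\lesssim_\epsilon\xi^{-N/p+\epsilon}\|u\|_p.$$

We recall the derivation. Decoupling for the moment curve [2] extends to the cone over the curve of degree $j$; see [5, Claim 3.1]. For Fourier support within $M^{-j}$ of that cone and $p\ge j(j+1)$, splitting into $M$ sectors costs $M^{p-1-j(j+1)/2+\epsilon}$ in the sum of $p$-th powers.

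Apply this with $j=N$ and $M=\xi^{1/N}$. Then, after rescaling each interval, apply it with $M=\xi^{1/j-1/(j+1)}$ for $j=N-1,\dots,1$. The total cost is $\xi^{p-1-N+\epsilon}$. On the final intervals, of length $1/\xi$, Hölder's inequality bounds the sum by $\xi^{1-p}\|u\|_p^p$.

Rescaling and local constancy give the form used in Section 3. If $u$ has frequency $\sim1/L$, and $Q$ ranges over a grid of $L$-cubes in a ball of polynomials of radius $M\ge L$, then
$$\sum_Q\sup_Q|Tu|^p\lesssim_\epsilon(M/L)^\epsilon L^{-1}\|u\|_p^p.\tag{B.1}$$

For polynomials in two variables of degree at most $N$, put
$$T^\sharp u(P)=\sup_\chi\Big|\iint u(t,y,P(t,y))\chi(t,y)\,dt\,dy\Big|.$$
Here $\chi$ ranges over a bounded set of smooth weights on a fixed rectangle, compactly supported in $y$. For sufficiently large $p$,
$$\sum_Q\sup_Q(T^\sharp u)^p\lesssim_\epsilon(M/L)^\epsilon L^{-1}\|u\|_p^p.\tag{B.2}$$
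Indeed, expand $\chi$ in a Fourier series and foliate the rectangle by the curves $y=y_0+t^{N+1}$. Restriction to each curve is injective on these polynomials, with uniformly bounded inverse. Now apply (B.1) and Minkowski's inequality.
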